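\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Strichartz with logarithmic trapping]{Strichartz inequalities on asymptotically conic manifolds with logarithmic trapping}
\author{Claude}
\date{Autonomous unpublished manuscript}

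\begin{abstract}
We prove the Strichartz inequality
$$\int_\R\int_M |u(t,z)|^4\,dg\,dt\le C\|u(0)\|_{\dot H^{1/4}(M)}^4$$
for the Schr\"odinger equation on every asymptotically conic three-manifold whose cut-off resolvent exceeds the non-trapping bound by at most a logarithm. Nothing is assumed about the curvature or the trapped set. In all dimensions we obtain every scale-invariant $L^q_tL^r_z$ estimate with $q>2$, $r<\infty$ and positive regularity. At regularity $L^2$ we obtain the non-endpoint estimates when the trapped geodesics are unstable, as in hyperbolic and normally hyperbolic trapping, and we show that in high dimensions the resolvent bound alone is not enough. The method also improves the non-endpoint estimates of Burq, G\'erard and Tzvetkov on every compact manifold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns Strichartz inequalities without loss of derivatives on manifolds that may have trapped geodesics. We replace the non-trapping condition in the $L^4$ inequality of Hassell, Tao and Wunsch \cite{HTW1} by a resolvent bound, and we study the range of exponents for which that bound suffices. We start with the hypotheses.

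\begin{definition}
A complete connected Riemannian manifold $(M,g)$ of dimension $n\ge2$ is \emph{asymptotically conic} if, outside a compact set, it has the form $(0,\eps_0)_x\times\partial M$ with metric $x^{-4}dx^2+x^{-2}k(x)$. Here $\partial M$ is a closed manifold and $k(x)$ is a family of metrics on it, smooth up to $x=0$. Let $\ang z$ be a smooth positive function equal to $1/x$ near infinity, and let $B_R=\{\ang z\le R\}$. We write $H=-\frac12\Delta_M$, and $\Phi_s$ for the geodesic flow on $T^*M$. The \emph{trapped set} $K\subset S^*M$ is the union of the bounded orbits.

We say that $M$ has \emph{logarithmic trapping} if for each $\chi\in C_c^\infty(M)$
\begin{equation}\label{R}
\|\chi(H-E\pm i0)^{-1}\chi\|_{L^2\to L^2}\le C_\chi E^{-1/2}\log E\qquad\text{for large }E.
\end{equation}
We say that the flow is \emph{unstable} if, for all $R$ and $N$, we have $\|d\Phi_s(\omega)\|\ge c_{R,N}s^N$ whenever $s\ge1$, $\omega\in S^*M$, and both $\omega$ and $\Phi_s\omega$ lie over $B_R$. On a compact manifold we use the same definition with $B_R=M$.
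\end{definition}

\begin{remark}
Non-trapping manifolds have both properties. In the presence of a trapped ray one cannot expect a better bound than \eqref{R}; see \cite{BBR}. The bound is known for hyperbolic trapped sets of negative pressure \cite{NZ} and for normally hyperbolic trapped sets \cite{WZ}; conic ends are attached by the gluing method of \cite{DV}. It is also known for surfaces whose compact part is negatively curved \cite{Zh}.
\end{remark}

\begin{remark}
The flow is unstable in all these cases. More generally, suppose that $TS^*M|_K$ has a continuous invariant splitting $E\oplus E'$ with $E\ne0$, and that some $d\Phi_{s_1}$, $s_1>0$, stretches all vectors of $E$ by a factor exceeding both $1$ and $\|d\Phi_{s_1}|_{E'}\|$. Then $d\Phi_{s_1}$ preserves and expands thin cones around $E$, and this persists in a neighbourhood of $K$. Since $\ang z$ is convex along geodesics near infinity, an orbit segment with ends over $B_R$ stays in a fixed compact set. By compactness it lies in that neighbourhood, apart from initial and final pieces of bounded length. Hence $\|d\Phi_s\|\ge ce^{cs}$.
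\end{remark}

We consider solutions $u(t)=e^{-itH}u(0)$ of $iu_t+\frac12\Delta_Mu=0$, and exponents
\begin{equation}\label{exp}
2<q<\infty,\qquad 2\le r<\infty,\qquad \sigma:=\frac n2-\frac2q-\frac nr\ge0 .
\end{equation}

\begin{theorem}\label{main}
Let $M$ be asymptotically conic with logarithmic trapping, and let $(q,r,\sigma)$ obey \eqref{exp}. Assume that $\sigma>0$ or that the flow is unstable. If $n\ge3$, then
\begin{equation}\label{str}
\|u\|_{L^q(\R;L^r(M))}\le C\|H^{\sigma/2}u(0)\|_{L^2(M)} .
\end{equation}
If $n=2$, the same holds with $[0,1]$ in place of $\R$ and $1+H$ in place of $H$.
\end{theorem}

The inequality of the abstract is the case $(n,q,r,\sigma)=(3,4,4,\frac14)$. One would like \eqref{R} by itself to give the case $\sigma=0$ as well. This is false.

\begin{theorem}\label{counter}
For every sufficiently large $n$ there is a smooth metric on $\R^n$, Euclidean outside a compact set, which has logarithmic trapping and for which
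$$\|u\|_{L^q([0,1];L^r)}\le C\|u(0)\|_{L^2}$$
fails for every pair with $2\le q<\infty$ and $\frac2q+\frac nr=\frac n2$.
\end{theorem}

The proof of Theorem \ref{main} also has a consequence for compact manifolds.

\begin{corollary}\label{compact}
Let $M$ be any closed manifold of dimension $n\ge2$, and let $(q,r,\sigma)$ obey \eqref{exp}. There is $\kappa>0$ such that
$$\|u\|_{L^q([0,1];L^r)}\le C\big\|(1+H)^{(\sigma+1/q)/2}(\log(2+H))^{-\kappa}u(0)\big\|_{L^2}.$$
One may take $\kappa=1/q$ if $\sigma>0$, or if the flow is unstable (for instance Anosov).
\end{corollary}

Let us compare these statements with earlier work. The inequality in \cite{HTW1} is local in time and assumes $K=\emptyset$. Under that assumption, all the exponents \eqref{exp} were reached in \cite{HTW2}. Global estimates, including the endpoint $q=2$, are due to Hassell and Zhang \cite{HZ} and to Bouclet and Mizutani \cite{BM}.

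Burq, Guillarmou and Hassell \cite{BGH} found that lossless estimates can survive trapping. They assumed negative curvature near the trapped set and a pressure condition; their result was made global in time in \cite{BM,ZZ}. Huang, Sogge, Tao and Zhang \cite{HSTZ} removed the pressure condition for negatively curved asymptotically hyperbolic surfaces, and Zhang \cite{Zh} did so for conic surfaces. These works combine \eqref{R} with an estimate at frequency $1/h$ on time intervals of length $h\log(1/h)$, and the latter estimate is derived from the sign of the curvature.

Theorem \ref{main} needs no curvature condition. It applies unconditionally to the normally hyperbolic trapping of \cite{WZ}, where to our knowledge no lossless Schr\"odinger estimate was known in the presence of conjugate points. An example is $\R\times S^{n-1}$ with metric $dw^2+(1+w^2)g_{S^{n-1}}$, $n\ge3$. Corollary \ref{compact} with $\kappa=0$ is the estimate of Burq, G\'erard and Tzvetkov \cite{BGT}. The value $\kappa=1/q$ was obtained for nonpositive curvature by Huang and Sogge \cite{HS}, following \cite{BHS}. We know of no earlier improvement valid for every metric.

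We keep the scheme of \cite{BGH}, and we quote the estimates at infinity and at low frequency from \cite{BM}. What is new is the estimate on logarithmic intervals. On any manifold, particles which leave a point in the same direction with different speeds drift apart. So the positions at two different times do not Poisson commute, and a positive commutator argument shows that a small wave packet cannot refocus. For $\sigma>0$ this finishes the proof, by an interpolation familiar from the torus (see \cite{KV}).

For $\sigma=0$ we also need to know that only wave packets saturate the short-time estimate. In Euclidean space this is the refined Strichartz inequality (see \cite{BV}). We deduce a version on manifolds from the bilinear estimates of Lee \cite{Lee} and Blair and Sogge \cite{BS}. Such bilinear estimates are also used in \cite{BHS,HS,HSTZ}.

Unlabelled norms are $L^2$ norms or operator norms on $L^2$. Constants do not depend on $h$ or on the data, and $C$ may change from line to line.

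\section{Commutators and an uncertainty inequality}\label{sec:comm}

Here and in Sections \ref{sec:over}--\ref{sec:refined}, $M$ may be asymptotically conic or compact; in both cases it has bounded geometry. For small $h>0$ put
$$P=h^2H,\qquad U(s)=e^{-isP/h},\qquad p(z,\zeta)=\tfrac12|\zeta|_g^2 .$$
The original time is $t=hs$. We use real cutoffs $\psi,\tilde\psi\in C_c^\infty((0,\infty))$ with $\tilde\psi=1$ near $\supp\psi$.

We quantize symbols supported in a fixed set $\{p\le C\}$ using a uniform atlas, in such a way that real symbols give self-adjoint operators. Fix a large $N$. If $a,b$ have $C^N$ norm at most $L$, with $L\ge1$, the standard calculus \cite{Zw} gives
\begin{equation}\label{calc}
\begin{gathered}
\|\Op(a)\|\lesssim\|a\|_\infty+h^{1/2}L,\qquad \Op(a)\Op(b)=\Op(ab)+O(hL^2),\\
\tfrac ih[\Op(a),\Op(b)]=\Op(\{a,b\})+O(hL^2).
\end{gathered}
\end{equation}
The commutator formula holds also with $P$ as one of the operators. Derivatives of $\Phi_s$ grow at most exponentially, so Duhamel's formula gives
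\begin{equation}\label{egorov}
U(-s)\Op(a)U(s)=\Op(a\circ\Phi_s)+O(he^{C|s|}L).
\end{equation}

The next lemma is a semiclassical form of an argument of Putnam \cite{Put}.

\begin{lemma}\label{unc}
Let $a,b$ be real symbols, let $c$ be a symbol with $|c|\lesssim1$, and suppose that $|\{a,b\}|\ge\gamma$ on $\supp c$. Assume that $1/\gamma$ and the $C^N$ norms of $a,b,c$ are at most $L$, with $L\ge2$. Let $\alpha,\beta\ge h^{3/4}$, and suppose that
$$\|f\|+\|f'\|\lesssim1,\qquad\|\Op(a)f\|\lesssim\alpha,\qquad\|\Op(b)f'\|\lesssim\beta.$$
Then
$$|\ang{\Op(c)f',f}|^2\lesssim\frac{\alpha\beta}{h\gamma}+h^{1/4}L^C .$$
\end{lemma}

\begin{proof}
We may assume $h^{1/4}L^C\le1$. Write $A=\Op(a)$, $B=\Op(b)$, and set
$$f_1=\Op(c)f',\qquad f_2=\Op(c/\{a,b\})f'.$$
By \eqref{calc}, $\|f_1\|+\gamma\|f_2\|\lesssim1$ and $\|Bf_1\|+\gamma\|Bf_2\|\lesssim\beta$. Also $i[A,B]f_2=hf_1+O(h^2L^C)$ and $[A,[A,B]]=O(h^2L^C)$.

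Our commutant is
$$\arctan(A/\alpha)=\int_\R\frac{e^{i\tau A}-1}{2i\tau}\,e^{-\alpha|\tau|}\,d\tau .$$
Since $[e^{i\tau A},B]=i\tau e^{i\tau A}[A,B]+O(\tau^2h^2L^C)$, we obtain
$$\ang{i[\arctan(A/\alpha),B]f_2,f_1}=\frac h\alpha\big\|(1+A^2/\alpha^2)^{-1/2}f_1\big\|^2+O\big(h^2L^C(\alpha^{-2}+\alpha^{-1})\big).$$
Expanding the commutator shows that the left side is $O(\beta/\gamma)$. Therefore
$$\big\|(1+A^2/\alpha^2)^{-1/2}f_1\big\|^2\lesssim\frac{\alpha\beta}{h\gamma}+h^{1/4}L^C.$$
As $\|(1+A^2/\alpha^2)^{1/2}f\|\lesssim1$, the lemma follows by Cauchy--Schwarz.
\end{proof}

\section{Littlewood--Paley reduction}

We now reduce Theorem \ref{main} to one frequency, one compact set and one logarithmic time interval, following \cite{BGH}.

\begin{proposition}\label{LP}
Let $M$ be asymptotically conic with logarithmic trapping, and let $(q,r,\sigma)$ obey \eqref{exp}. Suppose that for every real $\chi\in C_c^\infty(M)$ and every $\psi$ there is $c_0>0$ such that, for small $h$,
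\begin{equation}\label{logtime}
\|\chi U(s)\psi(P)f\|_{L^q([0,T];L^r)}\lesssim h^{-\sigma-1/q}\|f\|,\qquad T:=c_0\log(1/h).
\end{equation}
Then the conclusion of Theorem \ref{main} holds.
\end{proposition}

\begin{proof}
Define $r_0\le r$ by $\frac2q+\frac n{r_0}=\frac n2$. Fix a large $R_0$, and a cutoff $\psi_0\in C_c^\infty(\R)$ equal to one on a large interval around $0$. We quote three facts.

(a) By \cite[Theorems 1.2 and 1.3]{BM}, which need only a polynomial bound in \eqref{R},
\begin{align*}
\|\psi_0(H)e^{-itH}f\|_{L^q(\R;L^{r_0}(M))}&\lesssim\|f\|\qquad(n\ge3),\\
\|(1-\psi_0(H))e^{-itH}f\|_{L^q(\R;L^{r_0}(M\setminus B_{R_0}))}&\lesssim\|f\|\qquad(n\ge2).
\end{align*}

(b) By \cite{CV}, \eqref{R} holds without the logarithm if $\chi$ is replaced by $\ang z^{-1}1_{M\setminus B_{R_0}}$. Hence Kato's smoothing theorem gives, for $u(s)=U(s)\psi(P)f$ with $\|f\|=1$,
\begin{equation}\label{smooth}
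\int_\R\|\ang z^{-1}u\|_{L^2(M\setminus B_{R_0})}^2\,ds\lesssim1,\qquad\int_\R\|\ang z^{-1}u\|^2\,ds\lesssim\log(1/h).
\end{equation}

(c) The heat kernel has Gaussian upper bounds. So the Littlewood--Paley inequality holds in $L^r$ (see \cite{HZ,BM}), and $\|\tilde\psi(P)\|_{L^{r_0}\to L^r}\lesssim h^{-\sigma}$. For $n\ge3$, $H^{-\sigma/2}$ maps $L^{r_0}$ to $L^r$.

The low frequencies are controlled by (a) and (c) when $n\ge3$, and by Sobolev embedding on $[0,1]$ when $n=2$. Since $q,r\ge2$ and $dt=h\,ds$, it remains to prove
\begin{equation}\label{dyadic}
\|u\|_{L^q(\R_s;L^r)}\lesssim h^{-\sigma-1/q}
\end{equation}
for $u$ as in (b).

Let $\chi_a,\chi_b$ be bounded functions with separated supports, one of which is compact. Finite speed of propagation for the wave equation shows that $\chi_a\tilde\psi(P)\chi_b\ang z$ is $O(h^\infty)$ from $L^2$ to $L^r$. By \eqref{smooth} and conservation of mass, $\chi_a\tilde\psi(P)\chi_bu$ is then negligible in \eqref{dyadic}. Writing $u=\tilde\psi(P)u$, we obtain \eqref{dyadic} outside $B_{R_0+1}$ from (a) and (c). It remains to estimate $\chi\tilde\psi(P)\chi_1u$, where $\chi,\chi_1\in C_c^\infty(M)$, $\chi=1$ on $B_{R_0+1}$, and $\chi_1=1$ near $\supp\chi$.

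We have $(\partial_s+\frac ihP)\chi_1u=F$, where $F=\frac ih[P,\chi_1]u$ is supported in a compact set outside $B_{R_0}$. Integration by parts and \eqref{smooth}, applied to $u$ and $Pu$, give $\|F\|_{L^2(\R\times M)}\lesssim1$. Let $T$ correspond to $\chi$ and $\tilde\psi$, and divide $\R$ into consecutive intervals $J_k$ of length $T/2$. Choose $s_k\in J_{k-1}$ where $\|\chi_1u\|^2$ is at most its average over $J_{k-1}$. For $s\in J_k$,
$$\tilde\psi(P)\chi_1u(s)=U(s-s_k)\tilde\psi(P)\chi_1u(s_k)+\int_{s_k}^sU(s-s')\tilde\psi(P)F(s')\,ds'.$$
Apply \eqref{logtime} to the first term. For the second use \eqref{logtime}, the dual of the first bound in \eqref{smooth}, and the Christ--Kiselev lemma \cite{CK}, which applies as $q>2$. We get
$$h^{2\sigma+2/q}\|\chi\tilde\psi(P)\chi_1u\|_{L^q(J_k;L^r)}^2\lesssim\int_{J_{k-1}\cup J_k}\big(T^{-1}\|\chi_1u\|^2+\|F\|^2\big)\,ds .$$
By \eqref{smooth} the sum over $k$ is bounded. Since $\ell^2\subset\ell^q$, this proves \eqref{dyadic}.
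\end{proof}

\section{Overview of the proof of Theorem \ref{main}}\label{sec:over}

Fix $\chi$ and $\psi$. Cover $\supp\chi$ by finitely many small coordinate balls in which the Riemannian measure is Lebesgue measure. Let $h\le\rho\le h^{1/2}$. A \emph{packet of scale $\rho$} is a function $\varphi$, supported in a fixed compact subset of one of these charts, such that
\begin{equation}\label{packet}
\|\varphi\|+\rho^{-1}\|(z-z_0)\varphi\|+\frac\rho h\|(hD-\zeta_0)\varphi\|\le1
\end{equation}
for some \emph{centre} $(z_0,\zeta_0)$ in a fixed bounded set. Put
$$\Lambda(s)=\min\big(e^s,\ \inf\|d\Phi_s(\omega)\|\big),$$
where the infimum is over those $\omega$ with $p(\omega)\in\supp\psi$ for which $\omega$ and $\Phi_s\omega$ lie over the charts. By homogeneity, $\Lambda$ grows faster than any power of $s$ if the flow is unstable.

\begin{proposition}[Packets do not refocus]\label{corr}
We have $\Lambda(s)\gtrsim s$ for $s\ge1$. If $c_0$ is small and $1\le s\le2T$, then any two packets obey
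$$|\ang{U(s)\psi(P)\varphi',\varphi}|\lesssim\Lambda(s)^{-1/4}.$$
If both have scale $h$, the left side is $O(h^{1/10})$.
\end{proposition}

Let $S_jf$ be the restriction of $\chi U(s)\psi(P)f$ to $s\in[j,j+1]$. The short-time estimate of \cite{BGT} and Bernstein's inequality give
\begin{equation}\label{bgt}
\|S_jf\|_{L^qL^r}\lesssim h^{-\sigma-1/q}\|f\|
\end{equation}
for all exponents \eqref{exp}. Define
$$[f]_j=h\|f\|+\sup\big\{|\ang{U(s)\psi(P)f,\varphi}|:\ s\in[j,j+1],\ \varphi\text{ a packet}\big\}.$$

\begin{proposition}[Refined Strichartz inequality]\label{refined}
If $\sigma=0$ in \eqref{exp}, there is $\theta\in(0,1)$ such that
$$\|S_jf\|_{L^qL^r}\lesssim h^{-1/q}\|f\|^{1-\theta}[f]_j^\theta .$$
\end{proposition}

These propositions are proved in the next two sections. We first deduce \eqref{logtime} from them. Let $m_k$ be the largest norm of $S_iS_j^*:L^{q'}L^{r'}\to L^qL^r$ with $|i-j|=k$. By the $TT^*$ argument and Young's inequality,
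\begin{equation}\label{young}
\|\chi U(s)\psi(P)\|_{L^2\to L^q([0,T];L^r)}^2\lesssim\Big(\sum_{0\le k\le T}m_k^{q/2}\Big)^{2/q}.
\end{equation}
By \eqref{bgt}, $m_k\lesssim h^{-2\sigma-2/q}$ for all $k$. We improve this for $2\le k\le T$.

Suppose first that $\sigma>0$. The kernel of $S_iS_j^*$ is
$$\chi(z)\chi(z')\ang{U(s-s')\psi^2(P)\tilde\psi(P)\delta_{z'},\tilde\psi(P)\delta_z}.$$
Modulo $O(h^\infty)$, the function $\tilde\psi(P)\delta_z$ is $O(h^{-n/2})$ times a packet of scale $h$. By Proposition \ref{corr} the kernel is $O(h^{-n+1/10})$.

Now $2\sigma+2/q$ is an affine function of $(1/q,1/r)$ which equals $n$ at the origin. Since $\sigma>0$ and $q>2$, the point $(1/q,1/r)$ lies strictly between the origin and another point obeying \eqref{exp}. Interpolating between the kernel bound and \eqref{bgt} at that point gives $m_k\lesssim h^{-2\sigma-2/q+\eps}$ for some $\eps>0$. Thus \eqref{young} gives \eqref{logtime}, with no assumption on the flow.

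Suppose next that $\sigma=0$, and let $\Lambda_k=\inf_{|s-k|\le1}\Lambda(s)$. Take $F$ of norm one in $L^{q'}L^{r'}$ and put $f=S_j^*F$, so that $\|f\|\lesssim h^{-1/q}$. For $s\in[i,i+1]$ and a packet $\varphi$, let $f'=\psi(P)U(-s)\varphi$. Proposition \ref{corr} gives $[f']_j\lesssim\Lambda_k^{-1/4}$. So by Proposition \ref{refined},
$$|\ang{U(s)\psi(P)f,\varphi}|=|\ang{F,S_jf'}|\lesssim h^{-1/q}\Lambda_k^{-\theta/4}.$$
Hence $[f]_i\lesssim h^{-1/q}\Lambda_k^{-\theta/4}$. A second application of Proposition \ref{refined} yields
\begin{equation}\label{decay}
m_k\lesssim h^{-2/q}\Lambda_k^{-\theta^2/4}.
\end{equation}
If the flow is unstable, \eqref{young} again gives \eqref{logtime}. By Proposition \ref{LP}, Theorem \ref{main} follows.

\section{The geometry of wave packets}

In this section we prove Proposition \ref{corr}. Let $\varphi,\varphi'$ have scales $\rho,\rho'$, and put $\mu=h^{1/2}/\rho\ge1$ and $\mu'=h^{1/2}/\rho'\ge1$. Let $\chi_1,\chi_1'$ be fixed cutoffs in the two charts, equal to one where packets are supported. With $c=(\chi_1\circ\Phi_s)\psi(p)\chi_1'$, \eqref{calc} and \eqref{egorov} give
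\begin{equation}\label{pair}
\ang{U(s)\psi(P)\varphi',\varphi}=\ang{\Op(c)\varphi',U(-s)\varphi}+O(he^{Cs}).
\end{equation}

Take the $2n$ coordinates $z-z_0$, $\zeta-\zeta_0$ centred at the centre of $\varphi$. Cut them off outside a neighbourhood of $\supp(\chi_1\psi(p))$, compose them with $\Phi_s$, and call the results $a_1,\dots,a_{2n}$. Define $b_1,\dots,b_{2n}$ in the same way from $\varphi'$, but without composing with $\Phi_s$. All these symbols have $C^N$ norm at most $e^{Cs}$. If $c_0$ is small, \eqref{packet} and \eqref{egorov} imply
$$\|\Op(a_k)U(-s)\varphi\|\lesssim\alpha_k,\qquad\|\Op(b_l)\varphi'\|\lesssim\beta_l .$$
Here $\alpha_k=\max(\rho,h^{3/4})$ for a position coordinate and $\alpha_k=h/\rho$ for a momentum coordinate, and $\beta_l$ is defined likewise from $\rho'$.

On $\supp c$ the brackets $\{a_k,b_l\}$ are, up to sign, the entries of $d\Phi_s$. The brackets of two position coordinates are the entries of $\partial z(s)/\partial\zeta$, where $z(s)=z(s;z,\zeta)$ is the geodesic with data $(z,\zeta)$. Differentiating $z(s;z,\lambda\zeta)=z(\lambda s;z,\zeta)$ at $\lambda=1$ gives
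\begin{equation}\label{shear}
\frac{\partial z(s)}{\partial\zeta}\,\zeta=s\,\dot z(s).
\end{equation}
This shows that $\Lambda(s)\gtrsim s$, and that at each point of $\supp c$ some bracket of two position coordinates has size $\gtrsim1$. If $C_0$ is large, a bracket of size $\gtrsim1$ changes by at most a factor of two on a ball of radius $e^{-C_0s}$.

Split $c$ into at most $e^{Cs}$ pieces supported in such balls, and apply Lemma \ref{unc} to each piece with a suitable pair of position coordinates. For these pairs $\alpha_k\beta_l/h\lesssim(\mu\mu')^{-1}+h^{1/4}$, so
\begin{equation}\label{crude}
|\ang{U(s)\psi(P)\varphi',\varphi}|\lesssim e^{C_1s}\big((\mu\mu')^{-1/2}+h^{1/8}\big).
\end{equation}
For small $c_0$ this proves the claim about packets of scale $h$. Since $\Lambda(s)\le e^s$, it also proves the general claim when $\mu\mu'\ge e^{(2C_1+1)s}$.

In the remaining case all the $\alpha_k,\beta_l$ lie between $h^{1/2}e^{-Cs}$ and $h^{1/2}e^{Cs}$. Let $c_1$ be a cutoff to the ball of radius $e^{-C_0s}$ about the centre of $\varphi'$, equal to one on the ball of half that radius. We can write $c(1-c_1)=\sum_le_lb_l$ with $\|e_l\|_{C^N}\le e^{Cs}$. Hence replacing $c$ by $cc_1$ in \eqref{pair} costs $O(h^{1/2}e^{Cs})$.

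If $cc_1=0$ we are done. Otherwise let $D\ge\Lambda(s)$ be the norm of $d\Phi_s$ at a point of $\supp(cc_1)$. We choose the pair $(a_k,b_l)$ as follows.
\begin{itemize}
\item If $\mu\mu'\ge D^{1/2}$, take position coordinates given by \eqref{shear}. Then $\gamma\gtrsim1$ and $\alpha_k\beta_l=h/(\mu\mu')$.
\item If $\mu\mu'<D^{1/2}$, take the largest bracket. Then $\gamma\gtrsim D$ and $\alpha_k\beta_l\le h\mu\mu'$.
\end{itemize}
In both cases $\alpha_k\beta_l/(h\gamma)\lesssim D^{-1/2}$. Lemma \ref{unc} now bounds \eqref{pair} by $CD^{-1/4}+h^{1/8}e^{Cs}$, which is $O(\Lambda(s)^{-1/4})$ for small $c_0$. This proves Proposition \ref{corr}.

\section{The refined estimate in the near region}\label{sec:refined}

We now prove Proposition \ref{refined}. By \eqref{bgt} and H\"older's inequality it suffices to treat
$$q=r=q_0:=2(n+2)/n.$$
We may assume that $\chi$ is supported well inside one chart, that the time interval is $[0,s_0]$ with $s_0$ small, that $\|f\|=1$, and that $\eps:=[f]_0\ge h$ is small. Put $u(s)=U(s)\psi(P)f$.

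We recall the parametrix \cite{BGT,Zw}. Let $\chi_1$ be a cutoff in the chart with $\chi_1=1$ near $\supp\chi$, and let $\hat v$ denote the unitary semiclassical Fourier transform. For $v$ supported in $\supp\chi_1$ and $|s|\le s_0$, we have $U(s)\tilde\psi(P)v=\cE\hat v(s,\cdot)+O(h^\infty)\|v\|$ in every Sobolev norm. Here
$$\cE G(s,z)=h^{-n/2}\int e^{i\phi(s,z,\eta)/h}a(s,z,\eta;h)G(\eta)\,d\eta,$$
the phase is $\phi=z\cdot\eta-sp(z,\eta)+O(s^2)$, and $a$ is bounded in $C_c^\infty$. In particular $\chi u=\chi\cE G+O(h^\infty)$, where $G$ is the transform of $\chi_1u(0)$.

By a partition of unity it is enough to estimate $v=\cE'G$, where $\cE'$ has the same phase and an amplitude $a'$ of small support, with $z\in\supp\chi$. The phase obeys the Carleson--Sj\"olin conditions with definite curvature. So two known estimates apply, with norms taken in $(s,z)$.

The first, due to Bak and Seeger \cite[Theorem 1.2]{BaS}, is the Lorentz space bound
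\begin{equation}\label{lorentz}
\|\cE'G\|_{L^{q_0,2}}\lesssim h^{-1/q_0}\|G\|.
\end{equation}
For the second, fix $b$ with $\frac{n+3}{n+1}<b<\frac{n+2}n$. Suppose $G_1,G_2$ are supported in cubes of side $O(\delta)$ whose distance is comparable to $\delta$, with $\delta\ge Ch^{1/2}$. Then
\begin{equation}\label{bil}
\|\cE'G_1\,\cE'G_2\|_{L^b}^b\lesssim h^{-1}(h/\delta)^{n+2-nb}\big(\|G_1\|\|G_2\|\big)^b .
\end{equation}
This is \cite[Theorem 2.1]{BS} applied to one pair of cubes; it is the rescaled, lossless form of Lee's theorem \cite{Lee}.

We have $\|v\|_{L^{q_0}}^{q_0}\lesssim\|v\|_{L^{q_0,\infty}}^{q_0-2}\|v\|_{L^{q_0,2}}^2$. By \eqref{lorentz} it therefore suffices to find $\theta>0$ such that, for every $\rho>0$, the set $E=\{0\le s\le s_0,\ |v|>\rho^{-n/2}\}$ obeys
\begin{equation}\label{weak}
|E|\lesssim h^{-1}\rho^{n+2}\eps^\theta .
\end{equation}
Put $A=\eps^{-1/n}$. If $\rho^2\ge Ah$, Chebyshev's inequality in $L^2$ gives $|E|\lesssim\rho^n\le h^{-1}\rho^{n+2}/A$. So assume $\rho^2<Ah$.

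Let $\delta_*<1$ bound the diameter of the $\eta$-support of $a'$, and set
$$\delta_0=\min(Ah/\rho,\delta_*)\ge Ch^{1/2}.$$
Let $\mathcal D_k$, $k\ge0$, be nested grids of cubes of side $2^k\delta_0$. Take a smooth partition of unity $\{\beta_Q\}_{Q\in\mathcal D_0}$ at scale $\delta_0$, with $\beta_Q$ supported within $\delta_0/4$ of $Q$. For $Q\in\mathcal D_k$ let $\beta_Q$ be the sum over the cubes of $\mathcal D_0$ inside $Q$. Put $v_Q=\cE'(\beta_QG)$.

\begin{lemma}\label{small}
For $Q\in\mathcal D_0$ and $0\le s\le s_0$ we have $|v_Q(s,z)|\lesssim\eps^{1/2}\rho^{-n/2}$.
\end{lemma}

\begin{proof}
Write $v_Q(s,z)=\ang{G,\Gamma}$, where $\Gamma(\eta)=h^{-n/2}e^{-i\phi(s,z,\eta)/h}\overline{a'(s,z,\eta)}\beta_Q(\eta)$. By non-stationary phase, the inverse transform of $\Gamma$ is $O(h^\infty)$ where $\chi_1\ne1$. Using unitarity and the parametrix, we get
$$v_Q(s,z)=\ang{u(s),\varphi}+O(h^\infty),\qquad\varphi=\cE\Gamma(s,\cdot).$$
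The phase in the integral for $\varphi(z')$ is $\phi(s,z',\eta)-\phi(s,z,\eta)$. Its $\eta$-gradient has size comparable to $|z'-z|$, and its higher $\eta$-derivatives are $O(|z'-z|)$. Let $\zeta_0$ be the value of $\phi_z(s,z,\cdot)$ at the centre of $Q$. Integration by parts gives
$$|\varphi(z')|+\frac{|(hD-\zeta_0)\varphi(z')|}{\delta_0+|z'-z|}\lesssim_N(\delta_0/h)^n\big(1+\delta_0|z'-z|/h\big)^{-N}.$$
Since $h/\delta_0\le\delta_0$, $\varphi$ is $O((\delta_0/h)^{n/2})$ times a packet of scale $h/\delta_0$. Hence $|v_Q|\lesssim(A/\rho)^{n/2}\eps=\eps^{1/2}\rho^{-n/2}$.
\end{proof}

Write $Q\sim Q'$ if $Q,Q'\in\mathcal D_k$ do not touch but lie in a common block of $6\times\dots\times6$ cubes. Let $k_1\ge0$ be minimal with $2^{k_1}\delta_0\ge\delta_*$. We claim that pointwise
\begin{equation}\label{broad}
|v|\le3^n\max_{Q\in\mathcal D_0}|v_Q|+6^n\sum_{0\le k<k_1}\ \max_{Q\sim Q'\in\mathcal D_k}|v_Qv_{Q'}|^{1/2}.
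\end{equation}
This is a version of the broad--narrow decomposition of \cite{BG} which loses no constant from one scale to the next.

To prove it, fix a point. At level $k_1$, $v$ is the sum of the $v_Q$ over a block of $3^n$ cubes. Suppose we are given cubes of $\mathcal D_{k+1}$ lying in such a block. Among their children choose $Q^*$ with $|v_{Q^*}|$ maximal, and keep only the children that touch $Q^*$. These again lie in a block of $3^n$ cubes. Each discarded child obeys $Q\sim Q^*$ and $|v_Q|\le|v_Qv_{Q^*}|^{1/2}$. Iterating down to level zero gives \eqref{broad}.

By Lemma \ref{small}, the first term in \eqref{broad} is at most $\frac12\rho^{-n/2}$. If $k_1=0$, then $E$ is empty. Otherwise $\delta_0=Ah/\rho$, and at each point of $E$ there are $k$ and $Q\sim Q'$ in $\mathcal D_k$ with $|v_Qv_{Q'}|\gtrsim(1+k)^{-4}\rho^{-n}$. As $b\ge1$, for each $k$ we have $\sum_{Q\sim Q'}(\|\beta_QG\|\|\beta_{Q'}G\|)^b\lesssim1$. Chebyshev's inequality and \eqref{bil} now give
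$$|E|\lesssim\sum_{k\ge0}(1+k)^{4b}\rho^{nb}h^{-1}\Big(\frac\rho{2^kA}\Big)^{n+2-nb}\lesssim h^{-1}\rho^{n+2}A^{-(n+2-nb)}.$$
Since $n+2-nb>0$, this is \eqref{weak}. Proposition \ref{refined}, and with it Theorem \ref{main}, is proved.

\section{A counterexample at regularity $L^2$}\label{sec:ex}

We now construct the metric of Theorem \ref{counter}. Its trapped orbits are stretched strongly enough for \eqref{R} to hold, but along one of them the stretching is undone infinitely often. The trapped set sits at an inflection of the radial profile, as in \cite{CM}. A prescribed flow is placed on it by Ma\~n\'e's device of adding to the Hamiltonian a term linear in the momenta.

Let $\T=\R/2\pi\mathbf Z$ and $e=(1,\sqrt2)$. Take a small disc $D_+\subset\T^2$ with centre $x_+$, and its disjoint translate $D_-=D_++e/10$ with centre $x_-$. Let $\mathcal B$ be their convex hull. Choose small smooth functions $V\ge0$ and $W$ on $\T^2$ such that:
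\begin{itemize}
\item outside $D_+\cup D_-$, $V$ is a positive constant and $W=0$;
\item for $x\in D_+$, $V(x+e/10)=V(x)$ and $W(x+e/10)=-W(x)\le0$;
\item $V$ vanishes only at $x_\pm$;
\item near $x_+$, $V$ is a multiple of $|x-x_+|^6$ and $W$ is a constant $W_0>0$.
\end{itemize}
Define vector fields $X=V(x)\,e\cdot\partial_x$ on $\T^2$ and $Y=X+W(x)\sin y\,\partial_y$ on $\T^2_x\times\T_y$.

Let $n=m+5$ with $m\ge1$. Embed $\T_\vartheta\times\T^2_x\times\T_y\times\{v\in\R^m:|v|<2\}$ as an open subset of $S^{n-1}$, and write $|z|=1+w$ on $\R^n$. Let $(\nu,\tau,\xi,\eta,\mu)$ be dual to $(w,\vartheta,x,y,v)$. In the \emph{model region} $|w|\le\frac14$, $|v|\le1$, define the metric by
\begin{equation}\label{model}
2p=\nu^2+(1-w^3)\tau^2+2\tau\,Y\cdot(\xi,\eta)+(1-w)\big(|\xi|^2+\eta^2+|\mu|^2+|v|^2\tau^2\big).
\end{equation}
This is positive definite since $Y$ is small. In this region
\begin{equation}\label{Q}
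\cQ:=-\partial_wp=\tfrac12\big(3w^2\tau^2+|\xi|^2+\eta^2+|\mu|^2+|v|^2\tau^2\big).
\end{equation}

We extend the metric in the form $dw^2+g_w$. For $|w|\le\frac14$, use a cutoff in $v$ to patch the angular part of \eqref{model} to $1-w$ times the round dual metric. Then interpolate monotonically in $w$ to the Euclidean metric near $z=0$ and near infinity. In this way $\partial_wg_w$ is positive definite except where $w=0$ and $v=0$.

Along geodesics $\dot w=\nu$ and $\dot\nu=-\partial_wp\ge0$. A trapped geodesic thus has $\nu=\partial_wp=0$, and so $K=K_+\cup K_-$ with
$$K_\pm=\{\tau=\pm1,\ w=\nu=\eta=0,\ \xi=0,\ v=\mu=0\}.$$
On $K_+$ the geodesic flow is the flow of $\partial_\vartheta+Y$.

\begin{proposition}\label{resolvent}
This metric has logarithmic trapping.
\end{proposition}

The proof is in the appendix. Granting it, we show that the Strichartz estimates fail.

\begin{proof}[Proof of Theorem \ref{counter}]
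Take the orbit in $K_+$ with $y=0$ and $x(0)=x_++e/2$. Then $x(s)=x(0)+te$, where $ds=dt/V$. Since $\sqrt2$ is badly approximable, $x(s)$ has distance $\gtrsim1/(1+t)$ from $x_\pm$. Hence $t\lesssim s\lesssim(1+t)^7$.

Let $\Xi(s)$ be the differential of the flow of $X$. Differentiating the relation $s=\int_0^tV(x(0)+t'e)^{-1}dt'$ in $x(0)$ gives $\Xi=O((1+t)^8)$. Also $\det\Xi=V(x(s))/V(x(0))$, so $\Xi^{-1}=O((1+t)^{14})$.

Next put $\ell(s)=\int_0^sW\,ds'=\int_0^t(W/V)\,dt'$. Each passage through $D_+$ is followed by an identical passage through $D_-$, with the opposite sign of $W$. So $\ell\ge0$ always, and $\ell(s)=0$ whenever $x(s)\notin\mathcal B$.

Denoting variations by primes, the linearized geodesic equations are
\begin{gather*}
\dot w'=\nu',\qquad\dot\nu'=\dot\tau'=0,\qquad\dot\vartheta'=\tau'+X\cdot\xi',\\
\dot x'=(DX)x'+\xi'+\tau'X,\qquad\dot\xi'=-(DX)^T\xi',\\
\dot y'=Wy'+\eta',\qquad\dot\eta'=-W\eta',\qquad\dot v'=\mu',\qquad\dot\mu'=-v'.
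\end{gather*}
The $(v,\mu)$ block is a rotation. We have $\eta'=e^{-\ell}\eta'(0)$ and $y'=e^{\ell}\big(y'(0)+\eta'(0)\int_0^se^{-2\ell}\big)$. The other components are polynomially bounded by our estimates on $\Xi^{\pm1}$. Thus, in the model coordinates, the matrix $J(s)=\partial z(s)/\partial z+i\,\partial z(s)/\partial\zeta$ obeys
\begin{equation}\label{det}
|\det J(s)|\lesssim(1+t)^{C_0}\qquad\text{whenever }x(s)\notin\mathcal B,
\end{equation}
with $C_0$ \emph{independent of $m$}.

Let $f_h$ be the standard Gaussian coherent state at the initial point of the orbit. We use the propagation of coherent states \cite{CR} for fixed $s$. As $h\to0$, the function $h^{n/4}|U(s)f_h|(z(s)+h^{1/2}z')$ converges in $L^2_{\rm loc}$ to
$$c(s)\,|\det J(s)|^{-1/2}\exp\big(-|J(s)^{-1}z'|^2/2\big),$$
where the density factor $c(s)$ is comparable to one. If $\frac2q+\frac nr=\frac n2$, then $q(\frac12-\frac1r)=\frac2n$, and Fatou's lemma gives
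$$\liminf_{h\to0}\|e^{-itH}f_h\|^q_{L^q([0,1];L^r)}\gtrsim\int_0^\infty|\det J(s)|^{-2/n}\,ds .$$
Now $ds\gtrsim dt$, and $x(0)+te\notin\mathcal B$ for a set of $t$ of positive density. By \eqref{det} the integral diverges when $n\ge2C_0$.
\end{proof}

\section{Concluding remarks}

We first record the application to compact manifolds.

\begin{proof}[Proof of Corollary \ref{compact}]
Take $\chi=1$ in Section \ref{sec:over}. If $\sigma>0$ or the flow is unstable, we have \eqref{logtime}. In general \eqref{young}, \eqref{decay} and $\Lambda_k\gtrsim k$ give \eqref{logtime} with an extra factor $T^{1/q-\kappa}$ for some $\kappa>0$. The interval $0\le t\le1$ is covered by $O(1/(hT))$ intervals of semiclassical length $T$. Summing $q$th powers gives
$$\|e^{-itH}\psi(h^2H)f\|_{L^q([0,1];L^r)}\lesssim h^{-\sigma-1/q}T^{-\kappa}\|f\|,$$
with $\kappa=1/q$ in the first case. The Littlewood--Paley inequality \cite{BGT} finishes the proof.
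\end{proof}

Three questions are left open. Theorem \ref{main} does not cover $q=2$, where both the Christ--Kiselev lemma and our interpolation arguments are unavailable. Theorem \ref{counter} needs many non-dispersing directions $v$, and we do not know whether \eqref{R} alone gives the case $\sigma=0$ in low dimensions. Finally, we do not prove \eqref{R} for general hyperbolic trapped sets in dimensions $n\ge3$. By Theorem \ref{main}, that bound is all that is missing for the non-endpoint Strichartz estimates on such manifolds.

\section{Appendix: Proof of the resolvent estimate}

We prove Proposition \ref{resolvent} by positive commutators. In this section
$$T=C_1\log(1/h),\qquad\delta=T^{-1/5},\qquad\kappa=T^{-3/2},$$
with $C_1$ chosen below. We first construct a commutant for the flow of $Y$. Its logarithmic part is of the type used in \cite{FS,WZ}. Let $L_Y=\frac12(Y\cdot D+D\cdot Y)$ on $L^2(\T^2_x\times\T_y)$.

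\begin{lemma}\label{mourre}
If $C_1$ is large and $h$ is small, there is a self-adjoint operator $\cG$ with
$$\|\cG\|+\delta\|[D_{x,y},\cG]\|\le C,\qquad T\,i[L_Y,\cG]\ge c-C(hD_y)^2 .$$
\end{lemma}

\begin{proof}
We begin with the $y$ variable. Let $L=\frac12(\sin y\,D_y+D_y\sin y)$, and set
$$l(k)=\frac12\log\frac{1+k^2}{1+h^2k^2},\qquad A=-\tfrac12\big(\cos y\ l(D_y)+l(D_y)\cos y\big)-C_3\cos y .$$
Then $0\le l\le\log(1/h)$, and $l'$ is a symbol of order $-1$ uniformly in $h$. So $A$ and $[D_y,A]$ have norm $O(\log(1/h))$. Modulo operators which are uniformly of order $-1$,
$$i[L,A]=\sin y\ l(D_y)\sin y+\cos y\ (kl')(D_y)\cos y+C_3\sin^2y .$$
Since $kl'\ge1-(1+k^2)^{-1}-h^2k^2$, it follows that
$$\ang{i[L,A]f,f}\ge\|f\cos y\|^2+C_3\|f\sin y\|^2-C\|f\|_{H^{-1/2}}^2-C\|hD_yf\|^2,$$
with $C$ independent of $C_3$. By compactness of $L^2\subset H^{-1/2}$, we have $\|f\|^2_{H^{-1/2}}\le\eps\|f\|^2+C_\eps\|f\sin y\|^2$ for each $\eps>0$. Fixing $C_3$ large, we obtain
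\begin{equation}\label{A}
i[L,A]\ge\tfrac12-C(hD_y)^2 .
\end{equation}

Next we treat the $x$ variable. Let $0\le\chi_\pm\le1$ be cutoffs at scale $\delta$, equal to one within distance $\delta$ of $x_\pm$ and supported within distance $2\delta$. Put $\chi_*=\chi_++\chi_-$ and $\varrho=\delta^5/(V+\delta^6)$, and define
$$G(x)=-\int_0^\infty\varrho(x+te)\exp\Big(-\delta^{-1}\int_0^t\chi_*(x+t'e)\,dt'\Big)dt .$$
Since $\sqrt2$ is badly approximable, a segment in direction $e$ of length $1/\delta$ meets a transversal circle in $c\delta$-separated points. A segment of length $C/\delta$ meets it in a $\delta/2$-dense set. A passage at distance $d$ from $x_\pm$ contributes $O((1+d/\delta)^{-5})$ to $\int\varrho\,dt$. Hence $\int\varrho\,dt\lesssim1$ over every segment of length $1/\delta$, and the exponential is $O(e^{-c\delta t})$.

Moreover $|\nabla\varrho|\lesssim\varrho/\delta$, and the gradient of the exponent is $O(\delta^{-1}(1+\delta t))$. Thus $|G|+\delta|\nabla G|\le C$. Since $e\cdot\nabla G=\varrho+\delta^{-1}\chi_*G$, we find
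$$T\,XG\ge c-C\chi_*,\qquad|X\chi_\pm|\le C/T .$$
None of these constants depends on $C_1$.

Finally put $\cG=G+C_2T^{-1}(\chi_+-\chi_-)A$. It obeys the required norm bounds. As $W(\chi_+-\chi_-)=W_0\chi_*$, \eqref{A} gives
$$T\,i[L_Y,\cG]\ge c-C\chi_*+C_2W_0\chi_*\big(\tfrac12-C(hD_y)^2\big)-CC_2/C_1 .$$
Choose first $C_2$ and then $C_1$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{resolvent}]
Let $B_R$ be a large ball outside which the metric is Euclidean. Let $F$ be supported in $B_R$, and put
$$u=(P-\tfrac12-i0)^{-1}hF,\qquad N=\|u\|_{L^2(B_{2R})},\qquad\cF=\|F\|^2+\|F\|N+h^{1/2}N^2 .$$
It suffices to prove $N^2\lesssim T\cF$. This gives $N\lesssim T\|F\|$, which is \eqref{R}.

\emph{Away from $K$.} Outside $B_R$ we may represent $u$ by the free outgoing resolvent. This shows that $\|u\|_{L^2(B_{4R})}\lesssim N$. It also shows that, modulo $O(h^\infty)N$, $u$ is microlocalized to $\nu\ge\frac12$ in the shell $2R\le|z|\le3R$. Commuting $P$ with a radial cutoff which decreases from $1$ to $0$ across this shell, we bound $\|u\|^2$ on a smaller shell by $C\cF$.

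Every point of $S^*M\setminus K$ over $B_{2R}$ reaches that shell forwards or backwards in time. So the standard elliptic and propagation estimates \cite[Appendix E]{DZ} give
\begin{equation}\label{away}
\|Bu\|_{L^2(B_{2R})}^2\lesssim\cF
\end{equation}
for each fixed semiclassical operator $B$ of order zero whose wavefront set misses $K$.

\emph{Localization in $\nu$.} We work near $K_+$; the argument near $K_-$ is the same with $\cG$ replaced by $-\cG$. Call a symbol \emph{tame} if it is bounded and each of its derivatives is bounded by a power of $T$. For such symbols the errors in \eqref{calc} and in the sharp G\aa rding inequality are $O(hT^C)$, and their contributions are absorbed by $\cF$.

Let $\chi_0\in C_c^\infty(\R)$ have small support and equal one near $0$. Put
$$\pi_1=\chi_0(\cQ)\chi_0(\tau-1)\chi_0(\nu),\qquad\pi=\pi_1\,\chi_0(\nu/\kappa).$$
Let $\pi_0\ge0$ be a fixed compactly supported cutoff in the model region, supported where $\tau\ge\frac12$ and equal to one near $\supp\pi_1$. The function
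$$G_0=\nu+\big(2+\arctan(T^{1/2}w)\big)\frac\nu{(\nu^2+\kappa^2)^{1/2}}$$
is tame on $\supp\pi_0$, and there
$$H_pG_0\gtrsim\cQ+\frac{\kappa^2\cQ}{(\nu^2+\kappa^2)^{3/2}}+\frac{T^{1/2}}{1+Tw^2}\,\frac{\nu^2}{(\nu^2+\kappa^2)^{1/2}} .$$
So $H_pG_0\gtrsim\cQ/\kappa$ where $|\nu|\le\kappa$. Where $|\nu|\gtrsim\kappa$ we have $H_pG_0\gtrsim1/T$: use the first term if $w^2\ge1/T$, and the last term otherwise.

Commute $P$ with $\Op(\pi_0G_0)$, and use \eqref{away} for the term $G_0H_p\pi_0$. This gives $\ang{\Op(\pi_0H_pG_0)u,u}\le C\cF$. Write \eqref{Q} as $\cQ=\sum_jZ_j^2$, where the $Z_j$ are constant multiples of $w\tau$, $\eta$ and the components of $\xi$, $\mu$, $v\tau$. By the sharp G\aa rding inequality,
\begin{equation}\label{step}
\|\Op(\pi_1-\pi)u\|^2\lesssim T\cF,\qquad\|\Op(bZ_j)u\|^2\lesssim\kappa\cF
\end{equation}
for every tame $b$ supported in $\supp\pi_1\cap\{|\nu|\le\kappa\}$.

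\emph{At $K$.} Let $u_1=\Op(\pi)u$, with the quantization chosen so that $u_1$ is supported inside the model region. In view of \eqref{away} and \eqref{step}, it remains to show that $\|u_1\|^2\lesssim T\cF$.

Let $\hat Z_j$ be the differential operator with symbol $Z_j$. By \eqref{step}, $\|\hat Z_ju_1\|^2\lesssim\kappa\cF$. By Lemma \ref{mourre} the same bound holds for $\hat Z_j\cG u_1$, since $[\hat Z_j,\cG]=O(h/\delta)$.

We have $H_p\nu=\cQ$ and $H_p\tau=0$, and $\cQ$ is bounded below on $\supp\chi_0'(\cQ)$. Hence $H_p\pi=\kappa^{-1}b\cQ$ with $b$ as in \eqref{step}, and
$$h^{-1}(P-\tfrac12)u_1=\Op(\pi)F-i\kappa^{-1}\sum_j\hat Z_j\Op(bZ_j)u+O(hT^CN).$$
Pair this with $\cG u_1$ and move each $\hat Z_j$ to the other side. We obtain
\begin{equation}\label{flux}
|\ang{\tfrac ih[P,\cG]u_1,u_1}|\lesssim\cF .
\end{equation}

On the other hand, acting on half-densities, $P$ is the Weyl quantization of \eqref{model} plus $h^2$ times a smooth function. With $D=D_{x,y}$ we therefore have
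$$\tfrac ih[P,\cG]=hD_\vartheta\,i[L_Y,\cG]+\tfrac{1-w}2\big(hD\cdot i[D,\cG]+i[D,\cG]\cdot hD\big)+O(h).$$
The operator $hD_\vartheta$ commutes with $i[L_Y,\cG]$, and $u_1$ is localized to $\frac12\le hD_\vartheta\le2$ modulo $O(h^\infty)N$. So Lemma \ref{mourre} and \eqref{flux} give
$$T^{-1}\|u_1\|^2\lesssim\cF+\|hDu_1\|^2+\delta^{-1}\|hDu_1\|\,\|u_1\| .$$
Since $\|hDu_1\|^2\lesssim\kappa\cF$ and $\kappa\delta^{-2}\le1/T$, we conclude that $\|u_1\|^2\lesssim T\cF$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BaS} J.-G. Bak, A. Seeger, \emph{Extensions of the Stein--Tomas theorem}, Math. Res. Lett. 18 (2011).
\bibitem{BV} P. B\'egout, A. Vargas, \emph{Mass concentration phenomena for the $L^2$-critical nonlinear Schr\"odinger equation}, Trans. Amer. Math. Soc. 359 (2007).
\bibitem{BHS} M. Blair, X. Huang, C. Sogge, \emph{Strichartz estimates for the Schr\"odinger equation on negatively curved compact manifolds}, arXiv:2304.05247.
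\bibitem{BS} M. Blair, C. Sogge, \emph{On Kakeya--Nikodym averages, $L^p$-norms and lower bounds for nodal sets of eigenfunctions in higher dimensions}, J. Eur. Math. Soc. 17 (2015); arXiv:1301.7468.
\bibitem{BBR} J.-F. Bony, N. Burq, T. Ramond, \emph{Minoration de la r\'esolvante dans le cas captif}, C. R. Math. 348 (2010).
\bibitem{BM} J.-M. Bouclet, H. Mizutani, \emph{Global in time Strichartz inequalities on asymptotically flat manifolds with temperate trapping}, M\'em. Soc. Math. Fr.; arXiv:1602.06287.
\bibitem{BG} J. Bourgain, L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011).
\bibitem{BGT} N. Burq, P. G\'erard, N. Tzvetkov, \emph{Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds}, Amer. J. Math. 126 (2004).
\bibitem{BGH} N. Burq, C. Guillarmou, A. Hassell, \emph{Strichartz estimates without loss on manifolds with hyperbolic trapped geodesics}, Geom. Funct. Anal. 20 (2010).
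\bibitem{CV} F. Cardoso, G. Vodev, \emph{Uniform estimates of the resolvent of the Laplace--Beltrami operator on infinite volume Riemannian manifolds II}, Ann. Henri Poincar\'e 3 (2002).
\bibitem{CK} M. Christ, A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001).
\bibitem{CM} H. Christianson, J. Metcalfe, \emph{Sharp local smoothing for warped product manifolds with smooth inflection transmission}, Indiana Univ. Math. J. 63 (2014).
\bibitem{CR} M. Combescure, D. Robert, \emph{Semiclassical spreading of quantum wave packets and applications near unstable fixed points of the classical flow}, Asymptot. Anal. 14 (1997).
\bibitem{DV} K. Datchev, A. Vasy, \emph{Gluing semiclassical resolvent estimates via propagation of singularities}, Int. Math. Res. Not. (2012).
\bibitem{DZ} S. Dyatlov, M. Zworski, \emph{Mathematical Theory of Scattering Resonances}, Amer. Math. Soc., 2019.
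\bibitem{FS} F. Faure, J. Sj\"ostrand, \emph{Upper bound on the density of Ruelle resonances for Anosov flows}, Comm. Math. Phys. 308 (2011).
\bibitem{HTW1} A. Hassell, T. Tao, J. Wunsch, \emph{A Strichartz inequality for the Schr\"odinger equation on non-trapping asymptotically conic manifolds}, Comm. Partial Differential Equations 30 (2005).
\bibitem{HTW2} A. Hassell, T. Tao, J. Wunsch, \emph{Sharp Strichartz estimates on non-trapping asymptotically conic manifolds}, Amer. J. Math. 128 (2006).
\bibitem{HZ} A. Hassell, J. Zhang, \emph{Global-in-time Strichartz estimates on nontrapping, asymptotically conic manifolds}, Anal. PDE 9 (2016).
\bibitem{HS} X. Huang, C. Sogge, \emph{Strichartz estimates for the Schr\"odinger equation on compact manifolds with nonpositive sectional curvature}, J. Spectr. Theory (2025).
\bibitem{HSTZ} X. Huang, C. Sogge, Z. Tao, Z. Zhang, \emph{Lossless Strichartz and spectral projection estimates on unbounded manifolds}, arXiv:2504.07238.
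\bibitem{KV} R. Killip, M. Vi\c san, \emph{Scale invariant Strichartz estimates on tori and applications}, Math. Res. Lett. 23 (2016).
\bibitem{Lee} S. Lee, \emph{Linear and bilinear estimates for oscillatory integral operators related to restriction to hypersurfaces}, J. Funct. Anal. 241 (2006).
\bibitem{NZ} S. Nonnenmacher, M. Zworski, \emph{Quantum decay rates in chaotic scattering}, Acta Math. 203 (2009).
\bibitem{Put} C. R. Putnam, \emph{Commutation Properties of Hilbert Space Operators and Related Topics}, Springer, 1967.
\bibitem{WZ} J. Wunsch, M. Zworski, \emph{Resolvent estimates for normally hyperbolic trapped sets}, Ann. Henri Poincar\'e 12 (2011).
\bibitem{ZZ} J. Zhang, J. Zheng, \emph{Global-in-time Strichartz estimates for Schr\"odinger on scattering manifolds}, arXiv:1702.05811.
\bibitem{Zh} Z. Zhang, \emph{Strichartz and spectral projection estimates on asymptotically conic manifolds}, arXiv:2605.07629.
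\bibitem{Zw} M. Zworski, \emph{Semiclassical Analysis}, Amer. Math. Soc., 2012.
\end{thebibliography}

\end{document}
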